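\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\newcommand{\W}{\mathscr{W}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Vir}{Vir}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Conj}{Conjecture}

\title{Principal W-algebras of finite Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $W$-algebras for the non-crystallographic Coxeter groups $H_2$, $H_3$, $H_4$ and $I_2(8)$. They are simple, unitary, freely generated vertex operator algebras whose Zhu algebras are the rings of invariants of these groups. They occur at isolated irrational central charges and are not Drinfeld--Sokolov reductions of any simple Lie algebra. We also determine all finite Coxeter groups and background charges for which the Feigin--Frenkel construction produces a $W$-algebra, apart from one candidate of type $I_2(12)$.
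\end{abstract}

\maketitle

\section{Introduction}
Let $\W^k(\g)$ be the principal $W$-algebra of a simple Lie algebra $\g$ \cite{FL88,FF90}. Its Zhu algebra is the ring $\C[\h]^W$ of Weyl group invariants. This fact underlies Arakawa's determination of its irreducible characters \cite{Ara07} and his proof that the minimal series algebras are rational \cite{Ara15}, a theorem since extended to all exceptional $W$-algebras \cite{AvE23,McR}. The free field realization of $\W^k(\g)$ also uses nothing but the reflections of $W$. It is therefore natural to ask whether the Lie algebra is needed: is there a $W$-algebra for a Coxeter group which is not a Weyl group?

One would expect not. Bowcock and Watts \cite{BW92} recovered a Lie algebra from any family of $W$-algebras with a good classical limit, and no simple Lie algebra has the degrees of $H_3$ or $H_4$. We show that the answer is nevertheless yes. The new algebras escape that argument because they are isolated.

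Let $(W,S)$ be a finite Coxeter system of rank $r$ and $\h$ its complexified geometric representation, with unit simple roots $n_s$, so that $(n_s,n_t)=-\cos(\pi/m_{st})$. Let $H$ be the Heisenberg vertex algebra of $\h$. A vector $\rho\in\h$ defines the conformal vector
\[
T=\tfrac12\sum_i (e_i)_{(-1)}e_i+\sqrt2\,\rho_{(-2)}\1,\qquad c=r-24(\rho,\rho),
\]
where $\{e_i\}$ is an orthonormal basis. Put $p_s=(\rho,n_s)$. Let $\W^s\subset H$ be the vertex subalgebra generated by $T$ and the mirror $\h^s$ of $s$, and set
\[
\W(W,\rho)=\bigcap_{s\in S}\W^s .
\]
For generic $p_s$ the algebra $\W^s$ is the kernel of a screening operator, so this is the construction of Feigin and Frenkel \cite{FF96}.

Discarding the monomials which contain a derivative gives the \emph{symbol map} $\sigma\colon H\to\C[\h]$. It sends $\W(W,\rho)$ into $\C[\h]^W$. We call $\W(W,\rho)$ \emph{complete} if its image is all of $\C[\h]^W$. A complete algebra is freely generated by $r$ fields whose weights are the degrees of $W$ (Proposition \ref{Pro:free}).

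For $J\subset S$ let $W_J$ be the parabolic subgroup, $\h_J$ the span of the $n_s$ with $s\in J$, and $\rho_J$ the orthogonal projection of $\rho$ to $\h_J$.

\begin{MainTh}
\begin{enumerate}
\item $\W(W,\rho)$ is complete if and only if $\W(W_J,\rho_J)$ is complete for every two-element subset $J\subset S$.
\item Let $W$ be dihedral of order $2m$ and put $g=4\cos^2(\pi/m)$.
\begin{enumerate}
\item For $m=2$ the algebra is always complete.
\item For $m=3,4,6$ it is complete if and only if
\begin{equation}\label{eq:conic}
(p_1-\sqrt g\,p_2)(p_1-p_2/\sqrt g)=(g-1)^2/4g .
\end{equation}
\item For $m=5,8$ it is complete if and only if, up to order and a common sign,
\begin{equation}\label{eq:point}
p_1=\frac{i\,g}{2\sqrt{g-1}},\qquad p_2=\frac{i\,(2g-1)}{2\sqrt{g(g-1)}} .
\end{equation}
\item For $m=12$ it can be complete only under the condition in \textup{(c)}.
\item For all other $m$ it is never complete.
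\end{enumerate}
\item For each group in the following table there is a complete algebra $\W(W,\rho)$, and $\rho$ is unique up to sign and diagram automorphisms.
\[
\begin{array}{c|c|c}
W&\text{weights of the generators}&c\\ \hline
H_2=I_2(5)&2,\ 5&134+60\sqrt5\\
H_3&2,\ 6,\ 10&735+330\sqrt5\\
H_4&2,\ 12,\ 20,\ 30&8308+3720\sqrt5\\
I_2(8)&2,\ 8&350+252\sqrt2
\end{array}
\]
These vertex operator algebras are simple and unitary, and their Zhu algebras are isomorphic to $\C[\h]^W$. None of them is a universal $W$-algebra $\W^k(\g,f)$ of a simple Lie algebra $\g$.
\end{enumerate}
\end{MainTh}

For a Weyl group, (1) and (2) say that the complete algebras are exactly those on the curve of Feigin and Frenkel. Applying an automorphism of $\C$ to the structure constants in (3) gives four more simple vertex operator algebras, with the conjugate central charges.

The rank two entries have a history. Solving the Jacobi identities for an algebra with generators of weights $2$ and $d$ gives isolated solutions at $c=134\pm60\sqrt5$ for $d=5$ and at $c=350\pm252\sqrt2$ for $d=8$; see \cite{Bou88,BFK91,KW91} and the survey \cite{BS93}. Main Theorem accounts for these irrational numbers by the pentagon and the octagon, and its proof does not use those calculations. To our knowledge the relation with Coxeter groups, and the algebras of types $H_3$ and $H_4$, are new. A dispersionless classical limit has long been available for every finite Coxeter group, through Dubrovin's Frobenius structure on $\h/W$ \cite{Dub99}. Main Theorem measures how rarely it can be quantized inside free fields.

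The result has two limits. We do not decide whether the candidate of type $I_2(12)$ is complete. Also, the classification concerns the algebras $\W(W,\rho)$, and we make no claim about abstract freely generated vertex algebras.

\smallskip

The proof has three parts. First, we lift an invariant polynomial to a field, one derivative at a time. The obstruction lives on the discriminant, and a depth argument shows that it is detected in codimension two. This proves (1), and reduces $H_3$ and $H_4$ to the pentagon.

Second, at the point \eqref{eq:point} a screening operator extends to a three-term complex. That screening operators satisfy Serre-type relations is classical \cite{FF96}, and it is known that these relations depend on the momenta only modulo integers; see \cite{ST12}. Ours is such a relation with a non-zero integer shift, and we verify it directly. The anti-invariant polynomial of $W$ detects a class in the middle cohomology. For $m=5$ and $m=8$ the Euler characteristic then forces a new field of weight $m$.

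Third, the trace of a weight $m$ field on the degree one part of a Fock module gives an identity among the numbers $\cot^2(j\pi/2m)$. It can hold only for $m=3,4,5,6,8,12$.

\smallskip

The paper is organized as follows. Section \ref{sec:symbols} treats rank one and symbols. Section \ref{sec:reduction} contains the reduction to dihedral groups. The algebras of types $I_2(5)$ and $I_2(8)$ are constructed in Section \ref{sec:existence}, and the necessary conditions are derived in Section \ref{sec:constraints}. Section \ref{sec:unitary} concerns Zhu's algebra and unitarity. The parts are assembled in Section \ref{sec:proof}.

\smallskip

\noindent{\em Notation.} We identify $\h$ with $\h^*$, write $x^2=(x,x)$ and $\partial=L_{-1}$, and put $(q)_\infty=\prod_{j\geq1}(1-q^j)$ and $\varphi=(1+\sqrt5)/2$. A numerical subscript on a graded space denotes the conformal weight. The \emph{degree} of a vector in a module is its weight minus the lowest weight.

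\section{Screening operators and symbols}\label{sec:symbols}

We write $\W=\W(W,\rho)$ when no confusion can arise. The algebra $\W^s$ is the tensor product of the Heisenberg algebra of $\h^s$ and a universal Virasoro algebra of central charge $1-24p_s^2$.

Let $F_\lambda$ be the Fock module with top vector $e^\lambda$, and put $x=\rho-\lambda/\sqrt2$. The weight of $e^\lambda$ is $x^2-\rho^2$. As a $\W^s$-module, $F_\lambda$ is the tensor product of a Fock module for $\h^s$ and a Virasoro module. The latter has the character of the Verma module with lowest weight $(x,n_s)^2-p_s^2$.

Suppose that $p_s=(b-b^{-1})/2$ and put $\alpha=\sqrt2\,b\,n_s$. Then $e^\alpha$ is primary of weight $1$. For $(\alpha,\lambda)\in\Z$ the screening operator
\[
S_\alpha=\Res_zY(e^\alpha,z)\colon F_\lambda\to F_{\lambda+\alpha}
\]
is a homomorphism of $\W^s$-modules.

\begin{Lem}\label{Lem:rank-one}
Suppose that $b^2\notin\Q$.
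\begin{enumerate}
\item $S_\alpha\colon H\to F_\alpha$ is surjective with kernel $\W^s$.
\item If $(\alpha,\lambda)=-5$, then $S_\alpha$ is injective on $F_\lambda$.
\item If $(\alpha,\lambda)=-b^2$, then the Virasoro factor of the $\W^s$-module generated by $e^\lambda$ is simple. It has lowest weight $h=(3b^2-2)/4$ and character $q^h(1-q^2)/(q)_\infty$.
\end{enumerate}
\end{Lem}
\begin{proof}
We have $2(x,n_s)=b-(1+(\alpha,\lambda))b^{-1}$. Since $b^2\notin\Q$, the corresponding Verma module is simple unless this number is $\pm(jb-kb^{-1})$ with integers $j,k\geq1$. In that case it has length two, and its submodule is a Verma module generated in degree $jk$ \cite{FFu90}.

For $F_\alpha$ the number is $-b-b^{-1}$, and in (2) it is $b+4b^{-1}$. So these two Fock modules are simple over $\W^s$. In both cases $S_\alpha\neq0$. This proves (2), and (1) follows by comparing characters. In (3) the number is $2b-b^{-1}$, and a direct calculation shows that the singular vector $(L_{-1}^2-b^2L_{-2})e^\lambda$ of the Virasoro factor is zero.
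\end{proof}

Let $F^kH$ be the span of the monomials in the $u_{(-j)}$, $u\in\h$, for which $\sum(j-1)\geq k$. This filtration \cite{Li05} is finite in each weight. The associated graded algebra $G=\bigoplus_kG^k$ is the free differential algebra on $\h$, and $\sigma$ is the projection to $G^0=\C[\h]$. Each $G^k$ is a free $\C[\h]$-module of finite rank. The associated graded space of a vertex subalgebra is a differential subalgebra of $G$.

For a reflection subgroup $\Gamma\subset W$, let $G_\Gamma$ be the differential subalgebra generated by $\C[\h]^\Gamma$. The Jacobian of the basic invariants is non-zero, so their derivatives generate $G_\Gamma$ freely. Note that $G_\Gamma$ is in general smaller than the ring of invariants $G^\Gamma$. We abbreviate $G_{\langle s\rangle}$ and $G^{\langle s\rangle}$ to $G_s$ and $G^s$. The PBW theorem gives $\gr\W^s=G_s$.

\begin{Lem}\label{Lem:depth}
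Put $R=\C[\h]^W$ and $\mathcal Q=(G^k)^W/G_W^k$.
\begin{enumerate}
\item Let $p\in\h$ have stabilizer $\Gamma$. Near $p$, the pull-back of $\mathcal Q$ along $\h/\Gamma\to\h/W$ is $(G^k)^\Gamma/G^k_\Gamma$.
\item $\mathcal Q$ embeds in the sum of its stalks at the generic points of the discriminant. A section of $\mathcal Q$ defined outside a closed set of codimension at least $3$ extends to $\h/W$.
\item $G_W=\bigcap_{s\in S}G_s$.
\end{enumerate}
\end{Lem}
\begin{proof}
The map $\h/\Gamma\to\h/W$ is \'etale at $p$. The formation of invariants and of jets is compatible with this base change, which gives (1). In particular $\mathcal Q$ is supported on the discriminant.

Both $(G^k)^W$ and $G^k_W$ are free $R$-modules, so $\mathcal Q$ has projective dimension at most one. Its depth at a prime of height $d$ is therefore at least $d-1$, which gives (2).

An element of $\bigcap_sG_s$ is $W$-invariant, so it lies in $G_{s'}$ for every reflection $s'$. By (1) its class in $\mathcal Q$ vanishes at the generic points of the discriminant, and by (2) the class is zero.
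\end{proof}

\begin{Pro}\label{Pro:free}
We have $\gr\W\subset G_W$, with equality if and only if $\W$ is complete. In that case $\W$ is freely generated by any homogeneous lifts of the basic invariants.

If $W$ is dihedral of order $2m\geq6$, then $\W$ is complete if and only if $\dim\W_m>\dim\Vir_m$, where $\Vir$ is the subalgebra generated by $T$.
\end{Pro}
\begin{proof}
The inclusion is Lemma \ref{Lem: depth}(3). If $\W$ is complete, then $\gr\W$ contains the generators of the differential algebra $G_W$, so equality holds. In the dihedral case the weight $m$ part of $G_W$ is spanned by $\gr\Vir_m$ and one more basic invariant.
\end{proof}

\section{Reduction to dihedral groups}\label{sec:reduction}

For $J\subset S$ write $G_J=G_{W_J}$.

\begin{Lem}\label{Lem:gluing}
Let $x_s\in G^k$ be given for $s\in S$. Suppose that for each two-element subset $J\subset S$ there is $x_J\in G^k$ with $x_J-x_s\in G_s$ for both $s\in J$. Then there is $x\in G^k$ with $x-x_s\in G_s$ for all $s\in S$.
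\end{Lem}
\begin{proof}
Consider the affine involutions $v\mapsto x_s+s(v-x_s)$ of $G^k$. Those attached to the two elements of $J$ have the common fixed point $x_J$, so the involutions satisfy the Coxeter relations. The resulting affine action of the finite group $W$ has a fixed point. After subtracting it from all the data, we may assume that $x_s\in G^s$ and $x_J\in G^{W_J}$.

We claim that
\begin{equation}\label{eq:transport}
wx_s\equiv x_t\pmod{G_t}\qquad\text{whenever }wn_s=n_t .
\end{equation}
We use induction on the length of $w\neq1$, as in \cite{Deo82}. Choose $s'\in S$ with $\ell(ws')<\ell(w)$. Then $s'\neq s$; put $J=\{s,s'\}$. Write $w=w'v$, where $v\in W_J$ and $w'$ is minimal in its coset. Then $v\neq1$, and $w'$ sends the positive roots of $W_J$ to positive roots. Since $w'(vn_s)$ is a simple root, $vn_s=n_{s''}$ for some $s''\in J$. Hence
\[
vx_s\equiv vx_J=x_J\equiv x_{s''}\pmod{G_{s''}},
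\]
and the induction hypothesis applies to $w'$.

By \eqref{eq:transport}, the formula $\xi_{wsw^{-1}}=wx_s$ defines a $W$-equivariant family of classes $\xi_{s'}\in G^{s'}/G_{s'}$ indexed by all reflections. By Lemma \ref{Lem:depth}(1), this family is a section $\xi$ of $\mathcal Q$ over the generic points of the discriminant.

Let $p\in\h$ have stabilizer $wW_Jw^{-1}$ with $|J|=1$ or $2$. The element $wx_J$ is invariant under the stabilizer, and it represents $\xi_{s'}$ for every reflection $s'$ fixing $p$. By Lemma \ref{Lem:depth}(1), $\xi$ is regular at the image of $p$. The points with a stabilizer of larger rank have codimension at least $3$. By Lemma \ref{Lem:depth}(2), $\xi$ is therefore represented by some $x\in(G^k)^W$.

The class of $x-x_s$ in $G^s/G_s$ vanishes at the generic point of $\h^s$. It is zero by Lemma \ref{Lem:depth}(2) applied to $\langle s\rangle$.
\end{proof}

\begin{Th}\label{Th:reduction}
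$\W(W,\rho)$ is complete if and only if $\W(W_J,\rho_J)$ is complete whenever $|J|=2$.
\end{Th}
\begin{proof}
Put $\W^J=\bigcap_{s\in J}\W^s$. It is the tensor product of $\W(W_J,\rho_J)$ and the Heisenberg algebra of $\h_J^\perp$.

Suppose that $\W$ is complete, and let $B\subset\C[\h_J]^{W_J}$ be the graded algebra of symbols of $\W(W_J,\rho_J)$. Then $B\otimes\C[\h_J^\perp]$ contains $\C[\h]^W$. At a generic point of $\h_J^\perp$, the $W$-invariants contain a system of local coordinates on $\h/W_J$. So $B$ surjects onto the cotangent space of $\h_J/W_J$ at the origin. Hence $B=\C[\h_J]^{W_J}$.

Conversely, suppose that the rank two algebras are complete. Then $\gr\W^J=G_J=G_s\cap G_t$ for $J=\{s,t\}$. Let $f\in\C[\h]^W$ be homogeneous of degree $d>0$. We show by induction on $k\geq1$ that there is $a\in H_d$ with $\sigma(a)=f$ and
\[
a\in\W^s+F^kH\qquad\text{for all }s\in S .
\]
For $k=d$ this means that $a\in\W$. For $k=1$ any lift of $f$ will do.

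Assume that $a$ has been found for $k$. We first check that $a\in\W^J+F^kH$. If $a-a_J\in F^jH$ with $a_J\in\W^J$ and $j<k$, then the class of $a-a_J$ in $G^j$ lies in $G_s\cap G_t=\gr\W^J$. So $a_J$ can be improved by one step.

Now choose $a_s\in\W^s$ and $a_J\in\W^J$ congruent to $a$ modulo $F^kH$. Let $x_s,x_J\in G^k$ be the classes of $a-a_s$ and $a-a_J$. For $s\in J$ we have $a_s-a_J\in\W^s\cap F^kH$, so $x_J-x_s\in G_s$. Lemma \ref{Lem:gluing} provides $x$, which we may take of weight $d$. Subtracting a lift of $x$ from $a$ completes the induction step.
\end{proof}

\section{The pentagon and the octagon}\label{sec:existence}

In this section $W$ is dihedral of order $2m$ with $m=5$ or $8$, and $\rho$ is given by \eqref{eq:point}. We write $S=\{s_1,s_2\}$ and $\W^j=\W^{s_j}$. Put
\[
b_1=i/\sqrt{g-1},\qquad b_2=\sqrt g\,b_1,\qquad t=b_2^2=g/(1-g)\notin\Q .
\]
Then $p_j=(b_j-b_j^{-1})/2$. The vectors $\alpha=\sqrt2\,b_1n_1$ and $\beta=\sqrt2\,b_2n_2$ satisfy
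\begin{equation}\label{eq:gram}
\alpha^2=2t+2,\qquad\beta^2=2t,\qquad(\alpha,\beta)=-t .
\end{equation}
The projection of $\alpha$ to $\h^{s_2}$ is $\kappa=\alpha+\beta/2$, and $\kappa^2=3t/2+2$.

Let $L$ be the Virasoro factor of $\W^2$. It is simple, since $t\notin\Q$. For $\lambda\in\h^{s_2}$ let $E_\lambda$ be the Fock module of $\h^{s_2}$, so that $\W^2=L\otimes E_0$. By Lemma \ref{Lem:rank-one}(3), applied to $s_2$, the $\W^2$-submodule of $F_\alpha$ generated by $e^\alpha$ is
\[
K=X\otimes E_\kappa ,
\]
where $X$ is simple with lowest weight $h=(3t-2)/4$. Observe that
\begin{equation}\label{eq:three}
\kappa^2-2h=3 .
\end{equation}

By skew-symmetry, $Y(e^\alpha,z)$ maps $\W^2$ into $K((z))$. There it equals
\[
\psi(z)=\Phi(z)\otimes Y(e^\kappa,z),
\]
where $\Phi(z)$ is the primary field of weight $h$ from $L$ to $X$. Let $\Phi'(z)$ be the transposed primary field from $X$ to $L$. It is defined through the contravariant forms by $(\Phi'(z)v,a)=z^{-2h}(v,\Phi(z^{-1})a)$. Put
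\[
\psi'(z)=\Phi'(z)\otimes Y(e^\kappa,z)\colon K\to(L\otimes E_{2\kappa})((z)).
\]
This field is primary of weight $1$ for $T$. By \eqref{eq:three},
\begin{equation}\label{eq:zero}
\psi'(z)e^\alpha=z^3\bigl(e^{2\kappa}+O(z)\bigr).
\end{equation}
In particular $L\otimes E_{2\kappa}$ has lowest weight $5$. Taking residues, we obtain homomorphisms of Virasoro modules
\begin{equation}\label{eq:complex}
\W^2\xrightarrow{\ d_0\ }K\xrightarrow{\ d_1\ }L\otimes E_{2\kappa},\qquad d_0=\Res\psi,\quad d_1=\Res\psi' .
\end{equation}
Here $d_0$ is the restriction of $S_\alpha$. So $\ker d_0=\W$ by Lemma \ref{Lem:rank-one}(1).

\begin{Lem}\label{Lem:complex}
We have $d_1d_0=0$, and $d_1$ is surjective.
\end{Lem}
\begin{proof}
The vacuum expectation value of $\Phi'(z_1)\Phi(z_2)$ is a multiple of $(z_1-z_2)^{-2h}$. The other matrix coefficients are obtained from it by applying the operators
\[
\sum_{j=1,2}\bigl(z_j^{n+1}\partial_{z_j}+(n+1)hz_j^n\bigr).
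\]
So each of them is $(z_1-z_2)^{-2h}$ times a symmetric Laurent polynomial. Each matrix coefficient of $Y(e^\kappa,z_1)Y(e^\kappa,z_2)$ on $E_0$ is $(z_1-z_2)^{\kappa^2}$ times a symmetric Laurent polynomial. By \eqref{eq:three}, the matrix coefficients of $\psi'(z_1)\psi(z_2)$ are antisymmetric Laurent polynomials. Their coefficient of $z_1^{-1}z_2^{-1}$ vanishes, so $d_1d_0=0$.

Identify all the $E_\lambda$ with one polynomial ring. Give it the non-degenerate bilinear form for which the transpose of $u_{(n)}$ is $-u_{(-n)}$, $n\neq0$. Up to a power of $z$, the transpose of $Y(e^\kappa,z)$ is then $Y(e^\kappa,z^{-1})$.

The map $d_1$ lowers the degree by $4$. Its transpose is therefore the Fourier component of $\Phi(z)\otimes Y(e^\kappa,z)$ which raises the degree by $4$. This component is the restriction of $S_\alpha$ to $L\otimes E_\lambda\subset F_\lambda$, where $\lambda\in\h^{s_2}$ is determined by $(\alpha,\lambda)=-5$. It is injective by Lemma \ref{Lem:rank-one}(2).
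\end{proof}

Let $M=\ker d_1/\im d_0$. It is a graded Virasoro module with positive weights.

\begin{Lem}\label{Lem:class}
$\dim M_m\geq\dim M_{m-1}+1$.
\end{Lem}
\begin{proof}
The operator $\partial$ is injective on $M$. Indeed, a non-zero homogeneous vector killed by $\partial$ would generate a finite-dimensional $\mathfrak{sl}_2$-module all of whose weights are positive. So it suffices to show that $M_m\neq\partial M_{m-1}$.

Let $\Delta$ be the product of the positive roots, an anti-invariant of degree $m$. Define a linear form $\ell$ on $H_m$ by
\[
\sum_{w\in W}\det(w)\,w\sigma(a)=\ell(a)\Delta .
\]
It vanishes on $\W^1_m$, on $\W^2_m$ and on $\partial H_{m-1}$. By Lemma \ref{Lem:rank-one}(1) it descends to $(F_\alpha)_m$, where it vanishes on $\im d_0$ and on the image of $\partial$. Thus it is enough to find $a\in H_m$ with $\ell(a)\neq0$ and $S_\alpha a\in\ker d_1\subset K$.

Let $y\in\h^{s_2}$ satisfy $(y,\alpha)=1$, and let $0\neq y'\in\h^{s_1}$. Define commuting creation operators $f_j$ by
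\[
f(\zeta)=\sum_{j\geq0}f_j\zeta^j=\exp\Bigl(\sum_{n\geq1}y_{(-n)}\zeta^n/n\Bigr).
\]
They preserve $K$. Moving $Y(e^\alpha,z)$ or $\psi'(z)$ to the right of $f(\zeta)$ produces the factor $1-\zeta/z$. By \eqref{eq:zero}, the series $\psi'(z)f(\zeta_1)f(\zeta_2)e^\alpha$ has no pole at $z=0$. Hence
\begin{equation}\label{eq:cocycle}
f_jf_ke^\alpha\in\ker d_1\qquad(j,k\geq0).
\end{equation}

Put $a=y'_{(-1)}f_{m-1}\1$. Since $(y',\alpha)=0$, we have $S_\alpha a=-y'_{(-1)}f_{m-2}e^\alpha$. Now $y'$ is a linear combination of $y$ and $\alpha$, we have $y_{(-1)}=f_1$, and
\[
\alpha_{(-1)}f_je^\alpha=\partial(f_je^\alpha)-(j+1)f_{j+1}e^\alpha+f_1f_je^\alpha .
\]
Since $\ker d_1$ is stable under $\partial$, \eqref{eq:cocycle} gives $S_\alpha a\in\ker d_1$.

Finally, $\sigma(a)=y'y^{m-1}/(m-1)!$. Choose a complex coordinate $\xi$ on the real plane whose real axis is $\h^{s_2}$. Then $\Delta$ is proportional to $\xi^m-\bar\xi^m$. Up to scalars, $y=\xi+\bar\xi$ and $y'=e^{i\theta}\xi+e^{-i\theta}\bar\xi$ with $\sin\theta\neq0$. So $\ell(a)$ is a non-zero multiple of $\sin\theta$.
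\end{proof}

\begin{Th}\label{Th:existence}
For $m=5$ and $m=8$ the algebra $\W(W,\rho)$ is complete at the point \eqref{eq:point}.
\end{Th}
\begin{proof}
After multiplication by $(q)_\infty^2$, the characters of the three terms of \eqref{eq:complex} are $1-q$, $q-q^3$ and $q^5-q^6$. By Lemma \ref{Lem:complex},
\[
\dim\W_N-\dim M_N=\chi_N,\qquad\text{where }\ \sum_N\chi_Nq^N=\frac{1-2q+q^3+q^5-q^6}{(q)_\infty^2}.
\]
The coefficients of $(q)_\infty^{-2}$ begin $1,2,5,10,20,36,65,110,185$. This gives
\[
\chi_5=2,\quad\chi_7=3,\quad\chi_8=6,\qquad\text{while}\quad\dim\Vir_5=2,\quad\dim\Vir_7=4,\quad\dim\Vir_8=7 .
\]

For $m=5$, Lemma \ref{Lem:class} gives $\dim\W_5\geq3$. For $m=8$ we have $\dim M_7\geq\dim\Vir_7-\chi_7=1$. Lemma \ref{Lem:class} then gives $\dim M_8\geq2$, so $\dim\W_8\geq8$. In both cases Proposition \ref{Pro:free} applies.
\end{proof}

\section{Necessary conditions in rank two}\label{sec:constraints}

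In this section $W$ is dihedral of order $2m\geq6$, and we assume that $\W$ is complete. Put
\[
N=\binom m2,\qquad n=\lfloor m/2\rfloor,\qquad\tau_j=\cot^2\frac{(2j-1)\pi}{2m},\qquad\Sigma=\{\tau_1>\dots>\tau_n\}.
\]
For even $m$ the set $\Sigma$ is stable under inversion. \emph{Raising} an element $Y$ of a multiset will mean replacing it by $Y+N$.

Choose $p_j'$ with $p_j'^2=p_j^2+1$, and put
\[
A=\frac{p_1-p_2}2,\qquad B=\frac{p_1+p_2}2,\qquad E=A^2+B^2 .
\]
Define $A'$, $B'$, $E'$ in the same way from the $p_j'$. Then $A'B'=AB$ and $E'=E+1$. Also
\begin{equation}\label{eq:norm}
\rho^2=A^2(1+\tau_1^{-1})+B^2(1+\tau_1).
\end{equation}

\begin{Pro}\label{Pro:raising}
\begin{enumerate}
\item Let $m$ be odd and $j\in\{1,2\}$. The multiset $p_j'^2\Sigma$ is obtained from $p_j^2\Sigma$ by raising $\rho^2-p_j^2$.
\item Let $m$ be even. The multiset $\{A'^2/\tau+B'^2\tau\}_{\tau\in\Sigma}$ is obtained from $\{A^2/\tau+B^2\tau\}_{\tau\in\Sigma}$ by raising $Y_0=A^2/\tau_1+B^2\tau_1$.
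\end{enumerate}
\end{Pro}
\begin{proof}
Let $I$ be the harmonic invariant of degree $m$, normalized by $I=(\xi^m+\bar\xi^m)/2$ in a complex coordinate whose real axis is a mirror. Since $\W_1=0$, there is a quasi-primary $w\in\W_m$ whose symbol is a non-zero multiple of $I$.

We label Fock modules by $x=\rho-\lambda/\sqrt2$. For generic $x$, the modules labelled $x$ and $sx$ are isomorphic over $\W^s$. So the trace of the zero mode $w_0$ in each degree is a $W$-invariant polynomial in $x$, of degree at most $m$. Its leading term is given by the symbol. After rescaling $w$, the traces in degrees zero and one are
\[
w(x)=I(x)+k_0(x^2)\qquad\text{and}\qquad 2I(x)+k_1(x^2),
\]
for certain polynomials $k_0$ and $k_1$.

Let $x$ lie on the line $(x,n_j)=p_j$, and suppose that $h=x^2-\rho^2\neq0$. The Virasoro factor of the Fock module over $\W^j$ has lowest weight $0$. So the two-dimensional degree one space is shared between two composition factors.

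The first factor has the same top vector $v$, and its degree one space is spanned by $L_{-1}v$. The relations $[L_{-1},w_0]=-(m-1)w_{-1}$ and $[L_1,w_{-1}]=mw_0$ give
\[
L_1w_0L_{-1}v=(2h+2N)w(x)v .
\]
So $w_0$ acts on this line by $(1+N/h)w(x)$. The second factor has Virasoro lowest weight $1$. On its top, $w_0$ acts by $w(x')$, where $x'=x+(p_j'-p_j)n_j$.

We have $x'^2=x^2+1$. Adding the two eigenvalues, we find that on both lines
\begin{equation}\label{eq:trace}
hI(x')-(h-N)I(x)=k(x^2),
\end{equation}
with the same polynomial $k$.

Let $y$ be the coordinate along the mirror $\h^{s_j}$, so that $x^2=y^2+p_j^2$. Put $C(y,p)=\frac12\bigl((y+ip)^m+(y-ip)^m\bigr)$. Then $I(x)=\pm C(y,p_j)$ and $I(x')=\pm C(y,p_j')$.

For odd $m$ we have $C(y,p)=y\prod_{\tau}(y^2-\tau p^2)$. The part of \eqref{eq:trace} which is odd in $y$ gives (1).

For even $m$ the signs on the two lines are opposite. Put
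\[
P(x^2)=C(y_1,p_1)+C(y_2,p_2),\qquad y_j^2=x^2-p_j^2 ,
\]
and define $P'$ with $p_j'$ in place of $p_j$ and the same $y_j$. Subtracting the two identities \eqref{eq:trace} gives $hP'=(h-N)P$.

The polynomial $P$ has degree $n$ and leading coefficient $2$. It vanishes at $x^2$ whenever $x$ lies on the first line and on a $W$-translate of the second. The normals of two such lines make an angle $\vartheta$ which is an odd multiple of $\pi/m$, and then
\[
x^2=E+A^2/\tau+B^2\tau,\qquad\tau=\tan^2(\vartheta/2)\in\Sigma .
\]
For generic $p_1,p_2$ these $n$ numbers are distinct. So they are the roots of $P$ for all $p_1,p_2$. Since $x'^2=x^2+1$ and $E'=E+1$, the roots of $P'$ are the numbers $E+A'^2/\tau+B'^2\tau$. Together with \eqref{eq:norm} this gives (2).
\end{proof}

Put $d_j=\log(\tau_1/\tau_j)$.

\begin{Lem}\label{Lem:gaps}
\begin{enumerate}
\item If $m\geq7$, then $d_3<2d_2$. In particular $\Sigma$ is not a geometric progression.
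\item Let $m\geq8$. Then $d_4-2d_2$ is positive for $m<12$, zero for $m=12$, and negative for $m>12$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\theta=\pi/2m$. We have $\theta\frac{d}{d\theta}\log\tan k\theta=\eta(2k\theta)$, where $\eta(u)=u/\sin u$ is increasing and convex on $(0,\pi)$.

Hence $\tan3\theta/\tan\theta>3$. Also $\tan5\theta/\tan3\theta$ is at most its value for $m=7$, which is less than $2.61$. This proves (1).

For the same reason, $d_4-2d_2=2\log(\tan7\theta\tan\theta/\tan^23\theta)$ is strictly increasing in $\theta$. It vanishes at $\theta=\pi/24$ by the identity $\tan\theta\tan(\frac\pi3-\theta)\tan(\frac\pi3+\theta)=\tan3\theta$.
\end{proof}

We shall use the following remark several times. Suppose that $n\geq2$, that $u\neq u'$, and that the multisets $u\Sigma$ and $u'\Sigma$ differ in only one element. Then $uu'\neq0$, and $\Sigma$ is a geometric progression with ratio $(u'/u)^{\pm1}$.

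\begin{Th}\label{Th:necessary}
If $\W$ is complete, then $m\in\{3,4,5,6,8,12\}$. Moreover \eqref{eq:conic} holds for $m=3,4,6$, and \eqref{eq:point} holds, up to order and a common sign, for $m=5,8,12$.
\end{Th}
\begin{proof}
\emph{Odd $m$.} By Proposition \ref{Pro:raising}(1) and Lemma \ref{Lem:gaps}(1), $m$ is $3$ or $5$.

If $m=3$, then $\rho^2=(1+\tau_1)p_j^2$ for both $j$. If $m=5$, then $\tau_1/\tau_2=\varphi^6$ and $p_j'^2/p_j^2=\varphi^{\mp6}$. So for each $j$ one of the following holds:
\[
p_j^2=-\varphi^3/4,\quad\rho^2=(1+\tau_1)p_j^2<0;\qquad\text{or}\qquad p_j^2=\varphi^{-3}/4,\quad\rho^2=(1+\tau_2)p_j^2>0 .
\]
For both values of $m$ it follows that $p_1^2=p_2^2$. By \eqref{eq:norm}, $\rho^2=(1+\tau_1)p_1^2$ if $p_1=p_2$, and $\rho^2=(1+\tau_1^{-1})p_1^2$ if $p_1=-p_2$. Hence $p_1=p_2$, and for $m=5$ we have $p_1^2=-\varphi^3/4$. These conditions are \eqref{eq:conic} and \eqref{eq:point}, respectively.

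\smallskip
\emph{The cases $m=4,6$.} Comparing sums of squares in Proposition \ref{Pro:raising}(2) gives
\[
(2E+1)\sum_\tau\tau^2=N(2Y_0+N).
\]
For $m=4$ we have $\sum\tau^2=34$ and $Y_0=3E+2\sqrt2\,p_1p_2$. For $m=6$ we have $\sum\tau^2=195$ and $Y_0=7E+4\sqrt3\,p_1p_2$. In both cases the equation is \eqref{eq:conic}.

\smallskip
\emph{Even $m\geq8$.} If $AB=0$, the two multisets are $E\Sigma$ and $E'\Sigma$, which contradicts Lemma \ref{Lem:gaps}(1). So we may put $\gamma=B/A$ and $\gamma'=B'/A'$. Then
\[
A^2/\tau+B^2\tau=AB\bigl(\gamma\tau+(\gamma\tau)^{-1}\bigr).
\]
Thus $\gamma'\Sigma\cup\gamma'^{-1}\Sigma$ is obtained from $\gamma\Sigma\cup\gamma^{-1}\Sigma$ by replacing the pair $(\gamma\tau_1)^{\pm1}$ with a different pair of mutually inverse numbers.

Changing the sign of $p_2'$ inverts $\gamma'$. Since some elements are retained, we may therefore assume that $\gamma'/\gamma>0$. If $\gamma$ were not real, then $\gamma\Sigma$ and $\gamma'\Sigma$ would differ in exactly one element, which is impossible. So $\gamma$ and $\gamma'$ are real and have the same sign.

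Put $a=\log|\gamma|$, $a'=\log|\gamma'|$ and $l=\log\tau_1=d_n/2$. We may assume that $a'\geq0$. In the group ring of $\R$ we obtain, for some real $v$,
\begin{equation}\label{eq:group-ring}
z^{-l}D(z)\,(z^a+z^{-a}-z^{a'}-z^{-a'})=z^{a+l}+z^{-a-l}-z^v-z^{-v}\neq0,
\end{equation}
where $D(z)=\sum_jz^{d_j}$. Each of the two four-term expressions is, up to a signed monomial, a product of two binomials. So
\[
D(z)(1-z^X)(1-z^Y)=(1-z^U)(1-z^V).
\]
Here $X=\bigl||a|-a'\bigr|$ and $Y=|a|+a'$, the numbers $X,Y,U,V$ are positive, and
\[
\{|a+l|,\,|v|\}=\{(U+V)/2,\ |U-V|/2\}.
\]

Neither $U$ nor $V$ belongs to $\{X,Y\}$, because otherwise $D$ would be a geometric sum. The coefficients of $D$ are $0$ or $1$, so $U,V>X$ and $X<Y$. Modulo exponents at least $2X$ we then have
\[
D\equiv1+z^X+z^Y-z^U-z^V .
\]
Therefore $d_2=X$ and $U,V\geq2X$. By Lemma \ref{Lem:gaps}(1), $d_3=Y<2X$, and then $d_4\geq2X$. By Lemma \ref{Lem:gaps}(2), $m\leq12$.

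Suppose that $m=10$. Then $d_4>2X$, so the term $z^{2X}$ must cancel; say $U=2X$. Thus $D(z)(1-z^Y)=(1+z^X)(1-z^V)$. Apply the character $z^u\mapsto e^{2\pi iu/Y}$. Since $\frac12<X/Y<1$, we get $V\in Y\Z$. Hence $n=D(1)$ is even, although $n=5$. So $m$ is $8$ or $12$.

The symmetry $d_j+d_{n+1-j}=d_n$ now gives
\[
D=(1+z^X)(1+z^Y)\quad(m=8),\qquad D=(1+z^X+z^{2X})(1+z^Y)\quad(m=12).
\]
So $\{U,V\}$ is $\{2X,2Y\}$ or $\{3X,2Y\}$, and in both cases $|U-V|/2<X$. Also $l\geq(X+Y)/2$.

Suppose that $|a|<a'$. The top term of \eqref{eq:group-ring} is then negative, so $|a+l|=|U-V|/2$. But $|a|=(Y-X)/2$, so $a+l\geq X$, a contradiction. Hence $|a|>a'$, and the top term gives $|a+l|=|a|+l$. It follows that
\[
a=(d_2+d_3)/2,\qquad a'=(d_3-d_2)/2 .
\]

The equation $E'-E=1$ reads $AB(\gamma'+\gamma'^{-1}-\gamma-\gamma^{-1})=1$. It yields
\[
B^2=-\frac{\tau_1^2}{(\tau_1-\tau_2)(\tau_1-\tau_3)},\qquad A^2=-\frac{\tau_2\tau_3}{(\tau_1-\tau_2)(\tau_1-\tau_3)} .
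\]
This determines $(p_1,p_2)$ up to order and a common sign. For $m=8$ the result must be \eqref{eq:point}, by Theorem \ref{Th:existence}. For $m=12$ we have $\tau_2/\tau_1=5-2\sqrt6$ and $\tau_3/\tau_1=17-12\sqrt2$, and substitution again gives \eqref{eq:point}.
\end{proof}

\section{Zhu's algebra and unitarity}\label{sec:unitary}

\begin{Pro}\label{Pro:Zhu}
If $\W$ is complete, then its action on the top vectors of the Fock modules gives an isomorphism of Zhu's algebra $A(\W)$ with $\C[\h]^W$. In particular, the simple positive energy $\W$-modules are parametrized by $\h/W$.
\end{Pro}
\begin{proof}
The eigenvalue of the zero mode of $a\in\W$ on $e^\lambda$ is a $W$-invariant polynomial in $x=\rho-\lambda/\sqrt2$, as in the proof of Proposition \ref{Pro:raising}. If $a$ has weight $d$, the degree $d$ part of this polynomial is $(-\sqrt2)^d\sigma(a)$.

By Proposition \ref{Pro:free} and \cite{Zhu96}, $A(\W)$ is spanned by the ordered monomials in the $r$ generators. Their images form a basis of $\C[\h]^W$. The last assertion is Zhu's correspondence.
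\end{proof}

\begin{Pro}\label{Pro:unitary}
If every $p_s$ is purely imaginary, then $\W$ is unitary in the sense of \cite{DL14}, and simple.
\end{Pro}
\begin{proof}
Let $\Theta$ be the antilinear involution of $H$ which acts as $-1$ on the real span of the roots. It fixes $T$ and preserves each mirror, so it preserves $\W$.

Define a Hermitian form on $H_d$ by $\langle a,b\rangle\1=(-1)^d(\Theta a)_{(2d-1)}b$. By Wick's formula, it is the restriction of the form induced on the symmetric algebra by
\[
\langle u_{(-j)},v_{(-k)}\rangle=(u,v)\,\frac{(j+k-1)!}{(j-1)!\,(k-1)!}\qquad(u,v\text{ real}).
\]
Since $(j+k-1)!=\int_0^\infty x^{j+k-1}e^{-x}dx$, this form is positive definite.

We have $\W_0=\C\1$ and $\W_1=0$. So $\W$ has an invariant bilinear form with $(\1,\1)=1$ \cite{Li94}, and $\W$ is spanned by the derivatives of its quasi-primary vectors. On quasi-primary vectors of the same weight, the Hermitian form $(\Theta a,b)$ equals $\langle a,b\rangle$. By $\mathfrak{sl}_2$-invariance it is therefore positive definite on all of $\W$. Every proper ideal lies in the radical of the invariant form, so $\W$ is simple.
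\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Part (1) is Theorem \ref{Th:reduction}.

In part (2), the case $m=2$ is a tensor product of two Virasoro algebras. The necessity of the stated conditions is Theorem \ref{Th:necessary}. For $m=5,8$ sufficiency is Theorem \ref{Th:existence}, because changing the order or the common sign of $(p_1,p_2)$ is induced by an automorphism of $H$.

For $m=3,4,6$, the irreducible curve $p_j=(b_j-b_j^{-1})/2$, $b_1=\sqrt g\,b_2$, is the solution set of \eqref{eq:conic}. Feigin and Frenkel \cite{FF96} (see also \cite[Chapter 15]{FBZ04}) proved that, for generic $b_2$, the intersection of the kernels of the two screening operators is the principal $W$-algebra of type $A_2$, $B_2$ or $G_2$. This algebra is freely generated in weights $2$ and $m$, so $\W$ is complete at generic points of the curve. The spaces $\W^s_m$ vary algebraically with $\rho$ and have constant dimension. Hence $\dim\W_m$ is upper semicontinuous, and Proposition \ref{Pro:free} gives completeness on the whole curve.

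We turn to (3). The diagrams of $H_2$, $H_3$ and $H_4$ have one edge with $m=5$, and their other edges have $m=3$. By (1) and (2), the algebra is complete if and only if all the $p_s$ are equal to one number $p$ with $p^2=-\varphi^3/4$.

In that case $\rho^2=p^2\nu$, where $\nu$ is the sum of the entries of the inverse Gram matrix of the $n_s$. The row sums of that matrix are
\[
(2\varphi+2,\ 2\varphi+2),\qquad(9\varphi+6,\ 10\varphi+8,\ 5\varphi+5),
\]
\[
(84\varphi+52,\ 102\varphi+66,\ 68\varphi+46,\ 34\varphi+24),
\]
respectively. The formula $c=r+6\varphi^3\nu$ gives the first three central charges.

At the point \eqref{eq:point}, formula \eqref{eq:norm} gives
\[
c=2+\frac{24\,(3g^3+3g^2-4g+1)}{g(g-1)(4-g)} .
\]
For $g=2+\sqrt2$ this is $350+252\sqrt2$.

The weights of the generators are the degrees of $W$, by Proposition \ref{Pro:free}. The assertions on Zhu's algebra, unitarity and simplicity are Propositions \ref{Pro:Zhu} and \ref{Pro:unitary}.

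Finally, the weights $\Delta_j$ of the free generators of $\W^k(\g,f)$ satisfy $\sum_j(2\Delta_j-1)=\dim\g$ \cite{KRW03}. For our four algebras this sum is $12$, $33$, $124$ and $18$. None of these is the dimension of a simple Lie algebra. \qed

\smallskip

For $m=12$ the arguments of Section \ref{sec:existence} remain valid up to the final count. They give only $\dim\W_{12}\geq\dim\Vir_{12}$, which is one short of what is needed.

\begin{Conj}
The algebra $\W(I_2(12),\rho)$ is complete at the point \eqref{eq:point}. Thus there is a unitary vertex operator algebra of central charge $806+468\sqrt3$ which is freely generated in weights $2$ and $12$.
\end{Conj}

\end{document}
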